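\documentclass[10pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{hyperref}
\numberwithin{equation}{section}

\DeclarePairedDelimiter{\abs}{\lvert}{\rvert}
\DeclarePairedDelimiter{\norm}{\lVert}{\rVert}
\renewcommand{\Im}{\mathrm{Im}\,}
\newcommand{\ee}{\mathrm{e}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Bc}{\mathcal{B}}
\newcommand{\Hc}{\mathcal{H}}
\newcommand{\Kc}{\mathcal{K}}
\newcommand{\Lc}{\mathcal{L}}
\newcommand{\Nc}{\mathcal{N}}
\newcommand{\meg}{\leqslant}
\newcommand{\Meg}{\geqslant}
\newcommand{\eps}{\varepsilon}
\renewcommand{\phi}{\varphi}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\dbar}{\overline\partial}

\theoremstyle{definition}
\newtheorem{deff}{Definition}[section]
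\newtheorem{oss}[deff]{Remark}
\newtheorem{example}[deff]{Example}
\theoremstyle{plain}
\newtheorem{teo}[deff]{Theorem}
\newtheorem{lem}[deff]{Lemma}
\newtheorem{prop}[deff]{Proposition}
\newtheorem{cor}[deff]{Corollary}

\title[Interpolation and Densities along Affine Subspaces]{Interpolation in Bernstein Spaces and Densities along Affine Subspaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\thanks{{\em Math Subject Classification 2020} Primary: 32A15, 42C15. Secondary: 32A25, 32U05, 32V20, 93B07.}

\begin{abstract}
We prove that, in Bernstein and Fock spaces of several variables, every obstruction to interpolation is found, after a weak limit of translates and an arbitrarily small loss of type, on a set of positive density in an affine subspace. We deduce a geometric characterization, in every dimension, of the sequences which are interpolating for every spectrum with non-empty interior. We also obtain exact analogues of the density theorems of Beurling and Seip for all sequences of density zero in $\R^2$ and $\C^2$, and for a corresponding class in higher dimension. Applications are given to lacunary Fourier series, to observability on tori, and to Bernstein spaces on Siegel CR manifolds.
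\end{abstract}
\maketitle

\section*{Introduction}

Let $S$ be a separated subset of $\R$, and let $D^+(S)$ be its upper uniform density. A theorem of Beurling~\cite{Beurling} states that every bounded sequence on $S$ is the trace of an entire function of exponential type at most $\sigma$, bounded on $\R$, if and only if
\[
D^+(S)<\sigma/\pi .
\]
Apart from the case of equality, the same condition governs interpolation in $L^2$ (cf.~\cite{Kahane}). In particular, $S$ is interpolating for \emph{every} type exactly when $D^+(S)=0$. Seip and Wallst\'en~\cite{Seip,SeipWallsten} found the parallel statement for the Fock space of entire functions $f$ such that $f\ee^{-\alpha\abs{\,\cdot\,}^2}$ is bounded: a separated $S\subseteq\C$ is interpolating if and only if $D^+(S)<2\alpha/\pi$.

In several variables, upper bounds on the density remain necessary, by the theorems of Landau~\cite{Landau} and Lindholm~\cite{Lindholm}. They are not sufficient, not even when the density vanishes, since $S$ may have too many points on a line. The known sufficient conditions are of another nature. They ask that the points be far apart, or that $S$ split into subsets with this property (cf.~\cite{Kahane,KomornikLoreti,OlevskiiUlanovskii}), or that suitable plurisubharmonic weights with isolated poles exist (cf.~\cite{MassanedaThomas,Lindholm}, and~\cite{LuefWang} for lattices). These results do not decide which $S\subseteq\R^m$ are interpolating for every open spectrum. In the language of Kahane's memoir~\cite{Kahane}, these are the sequences with which every domain is associated, and his sufficient conditions are the basis of Jaffard's theorem~\cite{Jaffard} on the control of plates.

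Calzi and Peloso~\cite{CalziPeloso}, following~\cite{MPS}, introduced Bernstein spaces on Siegel CR manifolds. These spaces contain both theories: they are classical Bernstein spaces along the centre, and are built from Fock spaces in the complex tangential directions. In~\cite[Section 6]{CalziPeloso} the problem is raised of finding sharp conditions for sampling (cf.\ also~\cite{CalziPeloso2}). As for interpolation, a basic obstacle is the lack of a several-variable form of the theorems of Beurling and Seip.

Here we prove such a theorem for interpolation, for sparse sets. One might expect that all analytic subvarieties have to be taken into account. We show that affine subspaces are enough.

\section{Statement of the Main Results}

We treat two settings at the same time. In each of them there are a space $X$, a complex space $Y\supseteq X$, a class of functions $w$ on $Y$ called \emph{weights}, a reference weight $w_0$, and a number $\kappa$.
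\begin{itemize}
\item[(R)] $X=\R^m$, $Y=\C^m$, and $w(z)=H_K(\Im z)$, where $K$ is a compact convex set with non-empty interior and $H_K(h)=\sup_{\lambda\in -K}\la\lambda,h\ra$. We set $w_0(z)=\abs{\Im z}$ and $\kappa=1$.
\item[(C)] $X=Y=\C^n$, and $w(z)=w(z,z)$ is a positive definite hermitian form. We set $w_0(z)=\abs z^2$ and $\kappa=2$.
\end{itemize}
Subspaces of $X$ and their dimensions are real in (R) and complex in (C), so that a subspace $V$ has real dimension $\kappa\dim V$. We denote by $\la v\ra$ the line spanned by $v$. We write $w'\prec w$ if $w-w'\Meg\eps w_0$ for some $\eps>0$. In (R), this means that $K'$ lies in the interior of $K$.

\begin{deff}
For $p\in(0,\infty]$, let $\Bc^p_w$ be the space of entire functions $f$ such that $f\ee^{-w}$ is bounded on $Y$ and belongs to $L^p(X)$, with the quasi-norm $\norm{f\ee^{-w}}_{L^p(X)}$. A separated set $S\subseteq X$ is \emph{interpolating} for $\Bc^p_w$ if for every $b\in\ell^p(S)$ there is $f\in\Bc^p_w$ such that $f(s)\ee^{-w(s)}=b_s$ for every $s\in S$.
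\end{deff}

Thus $\Bc^p_w$ is the Bernstein space $\Bc^p_K(\R^m)$ in (R), and a Fock space in (C). In both cases $\abs f\meg C\norm f_{\Bc^p_w}\ee^w$ on $Y$. From now on, $S$ is a separated subset of $X$.

\begin{deff}
A set $S'$ is a \emph{weak limit} of $S$ if the counting measures of some translates $S-x_j$, $x_j\in X$, converge vaguely to that of $S'$. Given a subspace $V\neq\{0\}$, with a closed unit cube $Q_V$ centred at $0$, define
\[
N_V(R)\coloneqq\lim_{\delta\to0^+}\sup_{x\in X}\#\big(S\cap(x+RQ_V+B(0,\delta))\big),\qquad
D_V(S)\coloneqq\inf_{R>0}\frac{N_V(R)}{R^{\kappa\dim V}} .
\]
We call $D_V(S)$ the \emph{density of $S$ along $V$}.
\end{deff}

Covering large cubes with smaller ones, one sees that the infimum is also the limit for $R\to\infty$. In particular, $D_X(S)=D^+(S)$. We shall write $D^+(S'\cap V)$ for the upper uniform density computed in $V$.

\begin{teo}[Reduction Theorem]\label{teo:1}
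Take two weights $w'\prec w$. Assume that $S'\cap V$ is interpolating for $\Bc^\infty_{w'}$ whenever $S'$ is a weak limit of $S$, $V$ is a non-zero subspace, and $D^+(S'\cap V)>0$. Then, $S$ is interpolating for $\Bc^p_w$ for every $p\in(0,\infty]$.
\end{teo}

No uniformity in $S'$ or $V$ is assumed. Conversely, if $S$ is interpolating for $\Bc^\infty_{w'}$, then so are all the sets $S'\cap V$. The theorem leads to two complete characterizations.

\begin{teo}\label{teo:2}
For every $p\in(0,\infty]$, the following conditions are equivalent:
\begin{enumerate}
\item $S$ is interpolating for $\Bc^p_w$ for every weight $w$;
\item $D_V(S)=0$ for every non-zero subspace $V$ of $X$.
\end{enumerate}
\end{teo}

In (R), for $p=2$, condition (1) says that $(\ee^{i\la s,\,\cdot\,\ra})_{s\in S}$ is a Riesz sequence in $L^2(U)$ for every non-empty bounded open set $U$.

For a unit vector $v\in X$, define the critical density
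\[
\gamma_w(v)\coloneqq\frac{H_K(v)+H_K(-v)}{2\pi}\quad\text{in (R)},\qquad \gamma_w(v)\coloneqq\frac{2}{\pi}w(v)\quad\text{in (C)}.
\]

\begin{teo}[Density Theorem]\label{teo:3}
Assume that $D_V(S)=0$ whenever $\dim V\Meg2$. Then, $S$ is interpolating for $\Bc^\infty_w$ if and only if
\begin{equation}\label{eq:lines}
D_{\la v\ra}(S)<\gamma_w(v)\qquad\text{for every unit vector $v\in X$.}
\end{equation}
For $p\in(0,\infty)$, condition~\eqref{eq:lines} is sufficient for interpolation in $\Bc^p_w$, and the corresponding weak inequality is necessary.
\end{teo}

The assumption holds if $\sup_x\#(S\cap B(x,R))=o(R^{2\kappa})$. In $\R^2$ and in $\C^2$ it means exactly that $D^+(S)=0$.

\begin{example}
Consider $X=\R^2$.
\begin{itemize}
\item[{\tiny$\bullet$}] The set $\{(j,\sin j)\colon j\in\Z\}$ has bounded gaps, but is interpolating for every $K$. Indeed, its non-empty weak limits are translates of the sets $\{(j,\sin(j+\theta))\}$, which meet each line in a finite set (cf.~Lemma~\ref{lem:density}).
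\item[{\tiny$\bullet$}] The set $\{(j,\sqrt j)\colon j\Meg1\}$ has no three collinear points. It is interpolating for $\Bc^\infty_K$ if and only if the horizontal width of $K$ exceeds $2\pi$.
\item[{\tiny$\bullet$}] If $K$ is the disc of centre $0$ and radius $r\in(\pi,\sqrt2\pi)$, then $\Z^2$ satisfies~\eqref{eq:lines}. It is not interpolating, since the Fourier transform of $\sum(-1)^{j+k}\delta_{(j,k)}$ vanishes near $K$. Hence, $o(R^2)$ cannot be replaced by $O(R^2)$ above.
\end{itemize}
\end{example}

These results come from a structure theorem for measures with a spectral gap.

\begin{deff}
A \emph{test function} for $w$ is an entire function $f$ such that $f\ee^{-w}$ is rapidly decreasing on $Y$. A \emph{relation} for $w$ on $S$ is a non-zero family $c=(c_s)_{s\in S}$ such that $\norm c_w\coloneqq\sup_s\abs{c_s}\ee^{w(s)}<\infty$ and $\sum_sc_sf(s)=0$ for every test function $f$.
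\end{deff}

In (R), by the Paley--Wiener theorem, a relation is a non-zero measure $\sum c_s\delta_s$ with bounded masses whose Fourier transform vanishes in the interior of $-K$.

\begin{teo}\label{teo:4}
Assume that there is a relation for $w$ on $S$, and take $w'\prec w$. Then, there are a weak limit $S'$ of $S$, a subspace $V\neq\{0\}$, and a relation for $w'$ on $S'\cap V$ whose support $T$ satisfies
\[
\liminf_{R\to\infty}\frac{\#(T\cap B(0,R))}{R^{\kappa\dim V}}>0 .
\]
\end{teo}

We now list some applications. For subsets of $\Z^m$, only arithmetic progressions matter.

\begin{cor}\label{cor:1}
For $S\subseteq\Z^m$, the following conditions are equivalent:
\begin{enumerate}
\item for every non-empty open $U\subseteq\T^m$ there is $C_U$ such that $\norm f_{L^2(\T^m)}\meg C_U\norm f_{L^2(U)}$ for every $f\in L^2(\T^m)$ with spectrum in $S$;
\item for every non-zero $v\in\Z^m$, $\sup_{a\in\Z^m}\#\{1\meg j\meg k\colon a+jv\in S\}=o(k)$ for $k\to\infty$.
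\end{enumerate}
\end{cor}

For instance, the Gaussian primes satisfy (2), as one sees by sieving $a+jv$ with the Gaussian prime factors of the rational primes congruent to $1$ modulo $4$.

\begin{cor}\label{cor:2}
Let $P$ be a real polynomial on $\R^d$. Then, the following conditions are equivalent:
\begin{enumerate}
\item for every non-empty bounded open $U\subseteq\T^d\times\R$ there is $C_U$ such that $\norm f_{L^2(\T^d)}\meg C_U\norm{\ee^{itP(-i\partial)}f}_{L^2(U)}$ for every $f\in L^2(\T^d)$;
\item there are no $v\in\Z^d\setminus\{0\}$ and $k_j\in\Z^d$ such that the polynomials $r\mapsto P(k_j+rv)-P(k_j)$ converge to a polynomial of degree at most $1$.
\end{enumerate}
\end{cor}

The case $P(k)=\abs k^2$ is the classical observability of the Schr\"odinger equation (cf.~\cite{Jaffard,KomornikLoreti}). The next result concerns lost samples. A set $S_0$ is \emph{sampling} for $\Bc^\infty_w$ if $\norm f_{\Bc^\infty_w}\meg C\sup_{S_0}\abs f\ee^{-w}$ for every $f\in\Bc^\infty_w$.

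\begin{cor}\label{cor:3}
Let $S_0$ be sampling for $\Bc^\infty_w$, and let $S\subseteq S_0$ satisfy $D_V(S)=0$ for every $V\neq\{0\}$. Then, $S_0\setminus S$ is sampling for $\Bc^\infty_{w'}$ for every $w'\prec w$.
\end{cor}

Finally, let $\Nc=E\times F$ be a Siegel CR manifold, with the notation of~\cite{CalziPeloso}. Thus, $\Phi\colon E\times E\to F_\C$ is hermitian, and $\Lambda_+$ is the cone of the $\lambda\in F'$ for which $\la\lambda,\Phi\ra$ is positive definite. For $f$ entire on $E\times F_\C$, one sets $f_h(\zeta,x)=f(\zeta,x+i\Phi(\zeta)+ih)$. By~\cite[Section 3]{CalziPeloso}, the Bernstein space $\Bc^p_K(\Nc)$ consists of the $f$ such that $f_0\in L^p(\Nc)$ and $\abs{f_h}\meg C\ee^{H_K(h)}$ for some $C$ and all $h\in F$.

\begin{teo}\label{teo:5}
Let $K$ be a non-empty compact convex subset of $\Lambda_+$, and let $S$ be a separated subset of $E$ such that $D_V(S)=0$ for every complex subspace $V$ of dimension at least $2$. Then, every element of $\ell^\infty(S;\Bc^\infty_K(F))$ has the form $(f_0(s,\,\cdot\,))_{s\in S}$ with $f\in\Bc^\infty_K(\Nc)$ if and only if
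\[
D_{\C v}(S)<\frac2\pi\min_{\lambda\in K}\la\lambda,\Phi(v)\ra\qquad\text{for every unit vector $v\in E$.}
\]
In this case, the same extension property holds with $\infty$ replaced by any $p\in[1,\infty)$.
\end{teo}

\begin{oss}
We do not characterize the interpolating sets of positive density in dimension at least $2$: Theorem~\ref{teo:1} reduces the general problem to that case. On non-abelian Siegel CR manifolds we only treat the traces in Theorem~\ref{teo:5}, and we do not solve the sampling problem of~\cite{CalziPeloso}.
\end{oss}

Let us describe the proof of Theorem~\ref{teo:4}. A set of density zero lies in the zero set of a polynomial $P$ of small degree. A regularization of $\log\abs P$ then has a definite curvature, in at least one direction, at each point of the set. Large multiples of it still cost almost no type, and their Bergman kernels concentrate near hyperplanes. We multiply the relation by such a kernel, centred at a point chosen by a maximum principle, and the dimension of the support drops in the limit.

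Several ingredients are borrowed. Weak limits are due to Beurling~\cite{Beurling}. Auxiliary functions were combined with H\"ormander's estimates by Bombieri~\cite{Bombieri}, and these estimates were applied to interpolation in~\cite{BerndtssonOrtega}. The iteration in Lemma~\ref{lem:weights} is an elementary counterpart of Ko\l odziej's uniform estimate~\cite{Kolodziej}, and Lemma~\ref{lem:kernel} is a variant of the off-diagonal estimates in~\cite{Delin}. The statement was suggested by a principle of algebraic geometry: a few points which fail to impose independent conditions must lie on a curve of low degree (cf.~\cite{Reider,ElliaPeskine}).

Section~\ref{sec:2} collects the facts on weak limits that we need. Sections~\ref{sec:3} and~\ref{sec:4} contain the construction of the weights and the estimates of their kernels. In Section~\ref{sec:5} we prove Theorems~\ref{teo:1}, \ref{teo:2}, \ref{teo:3} and~\ref{teo:4} and the corollaries. Theorem~\ref{teo:5} is proved in Section~\ref{sec:6}.

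\section{Weak Limits and Relations}\label{sec:2}

The weak limits of $S$ form a compact metrizable space $W(S)$, which contains the weak limits of each of its elements. For $x\in X$, set
\[
\tau_xf(z)\coloneqq f(z-x)\quad\text{in (R)},\qquad \tau_xf(z)\coloneqq f(z-x)\ee^{2w(z,x)-w(x)}\quad\text{in (C)}.
\]
Then, $\abs{\tau_xf}\ee^{-w}$ is the translate of $\abs f\ee^{-w}$ by $x$. By transposition, a family $c$ on $S$ may be translated to a family $c'$ on $S-x$ with $\abs{c'_{s-x}}\ee^{w(s-x)}=\abs{c_s}\ee^{w(s)}$, and relations are mapped to relations.

\begin{oss}\label{oss:limit}
Let $c^{(j)}$ be families on translates of $S$, with $\norm{c^{(j)}}_w\meg1$. Along a subsequence, the translates converge to some $S'\in W(S)$, and the measures $\sum c^{(j)}_s\delta_s$ converge vaguely to a measure $\sum_{s\in S'}c_s\delta_s$ with $\norm c_w\meg1$. Since all the sets have the same separation, the pairings with every test function converge as well.
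\end{oss}

\begin{lem}\label{lem:density}
One has $D_V(S)=\max_{S'\in W(S)}D^+(S'\cap V)$. In addition, the function $v\mapsto D_{\la v\ra}(S)$ is upper semicontinuous on the unit sphere.
\end{lem}

\begin{proof}
Set $k=\kappa\dim V$ and $D=D_V(S)$. By compactness, $N_V(R)$ is the maximum of the upper semicontinuous function $n_R\colon S'\mapsto\#(S'\cap RQ_V)$ on $W(S)$. Hence, $D^+(S'\cap V)\meg D$ for every $S'\in W(S)$.

Choose $S_j\in W(S)$ with $n_j(S_j)\Meg Dj^k$, and let $\mu_j$ be the law of $S_j-x$ for $x$ uniformly distributed in $(j+\sqrt j)Q_V$. For $R\meg\sqrt j$,
\[
\int n_R\,\dd\mu_j\Meg DR^k\frac{j^k}{(j+\sqrt j)^{k}} .
\]
Therefore, a cluster point $\mu$ of $(\mu_j)$ satisfies $\int n_R\,\dd\mu\Meg DR^k$ for every $R$. The functions $n_R/R^k$, $R=1,2,\dots$, are uniformly bounded, so that Fatou's lemma provides $S'$ with $\limsup_Rn_R(S')/R^k\Meg D$.

For the last assertion, use the cube spanned by $v$ in (R), and by $v,iv$ in (C). Then, each function $v\mapsto N_{\la v\ra}(R)$ is upper semicontinuous by its definition.
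\end{proof}

We say that $S$ is \emph{uniformly minimal} for $w$ if there are $C>0$ and entire functions $g_s$, $s\in S$, such that $\abs{g_s}\meg C\ee^w$, $g_s(0)=1$, and $g_s=0$ on $(S-s)\setminus\{0\}$. By Montel's theorem, this property passes to weak limits. The same is true for interpolation in $\Bc^\infty_w$, since the open mapping theorem bounds the norms of the solutions.

\begin{lem}\label{lem:duality}
The following hold:
\begin{enumerate}
\item if $S$ is interpolating for $\Bc^p_w$ for some $p$, then it is uniformly minimal for $w$;
\item if $S$ is uniformly minimal for some $w'\prec w$, then it is interpolating for $\Bc^p_w$ for every $p\in(0,\infty]$, and there is no relation for $w$ on $S$;
\item if there is no relation for $w$ on any weak limit of $S$, then $S$ is uniformly minimal for $w$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) This follows from the open mapping theorem.

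(2) Choose an entire $h$ with $h(0)=1$ such that $h\ee^{w'-w}$ is rapidly decreasing on $Y$, and set $f_s=\tau_s(hg_s)$. Then,
\[
\abs{f_s(z)}\ee^{-w(z)}\meg C_k(1+\abs{z-s})^{-k}
\]
for every $k$, and $f_s\ee^{-w}$ equals $1$ at $s$ and $0$ on $S\setminus\{s\}$. Hence, $\sum_sb_sf_s$ solves the interpolation problem for every $p$. Pairing a relation $c$ with $f_s$ gives $c_s=0$.

(3) We claim that there is $C>0$ such that
\[
\norm c_w\meg C\sup\Big\{\abs[\Big]{\sum_sc_sf(s)}\colon\text{$f$ is a test function, }\abs f\meg\ee^w\Big\}
\]
for every finitely supported $c$ on $S$. Otherwise, there are $c^{(j)}$ of norm $1$ for which the supremum tends to $0$. Translate them so that the norm is attained at $0$. Then, Remark~\ref{oss:limit} produces a relation on a weak limit of $S$, which is a contradiction.

Now, let $T\subseteq S$ be finite. By the claim and the bipolar theorem, the unit ball of $\ell^1(T)$ lies in the closure of the set of the traces $(f\ee^{-w})|_T$, with $f$ entire and $\abs f\meg C\ee^w$. It remains to let $T$ increase to $S$ and to apply Montel's theorem.
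\end{proof}

\section{Plurisubharmonic Weights on Sparse Sets}\label{sec:3}

In this section and in the next one, $V$ is a subspace of $X$ of dimension $N\Meg1$, and we identify its complex span with $\C^N$. Thus, $V=\R^N$ in (R) and $V=\C^N$ in (C). Balls are closed balls of $\C^N$. We write $[z]=(1+\abs z^2)^{1/2}$, and $\Lc u(z;v)=\sum\partial_j\dbar_ku(z)v_j\overline{v_k}$ for the Levi form of $u$.

We need the following form of the Remez inequality. If $P$ is a holomorphic polynomial of degree at most $d$, and $A\subseteq V\cap B(0,2R)$ has measure $\abs A>0$ in $V$, then
\begin{equation}\label{eq:remez}
\max_{B(0,R)}\abs P\meg\big(C_NR^{\kappa N}/\abs A\big)^d\sup_A\abs P .
\end{equation}
It follows from the inequality of Brudnyi and Ganzburg~\cite{BrudnyiGanzburg}, applied to the real polynomial $\abs P^2$ on $V\cap B(0,2R)$. In (R), one also uses that the maximum of $\abs P$ on a complex ball is at most $C_N^d$ times its maximum on the real ball.

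\begin{lem}\label{lem:weights}
Let $T\subseteq V$ be separated, with $0\in T$. There is $c_1>0$, depending only on $N$, such that for every $\beta>0$ there are $\delta,R_0>0$ with the following property. If $R\Meg R_0$ and $T_0\coloneqq T\cap B(0,R)$ has at most $(\delta R^\kappa)^N$ elements, then there are sets
\[
T_0\supseteq T_1\supseteq\dots\supseteq T_J\supsetneq T_{J+1}=\emptyset
\]
and smooth plurisubharmonic functions $u_0,\dots,u_J$ on $\C^N$ such that:
\begin{enumerate}
\item $u_j(z)\meg\beta R^\kappa(1+\log^+(\abs z/R))$ for every $j$ and $z$;
\item if $s\in T_i\setminus T_{i+1}$, then $u_i(s)\Meg0$, and $u_i(s)\Meg1+\max_{B(s,1)}u_j$ for every $j>i$;
\item if $s\in T_j$, then there is a complex linear form $\ell$ of norm $1$ such that $\Lc u_j(z;v)\Meg c_1\ee^{-\abs{z-s}}\abs{\ell(v)}^2$ for all $z,v\in\C^N$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $\chi$ be the multiple of $\ee^{-[z]}$ with integral $1$ on $\C^N$, so that
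\begin{equation}\label{eq:chi}
\chi(z)\Meg\ee^{-\abs{z-z'}}\chi(z') .
\end{equation}
The function $b(z)=\log^+(\abs z/R)$ is $1/R$-Lipschitz. We choose $R_0\Meg1$ so that $\chi*b\meg b+1$ for $R\Meg R_0$. Set
\[
\delta_j=16^{-j}\delta,\qquad d_j=N\delta_jR^\kappa,\qquad t_j=\delta_j^{1/2}R^\kappa .
\]

\textsc{Step I.} Assume that $T_j$ has been defined, and that $1\meg\#T_j\meg(\delta_jR^\kappa)^N$. The polynomials of degree at most $\delta_jR^\kappa$ in each variable form a space of dimension larger than $\#T_j$. Hence, some $P_j\neq0$ of degree at most $d_j$ vanishes on $T_j$. We normalize it by $\max_{B(0,R)}\abs{P_j}=1$, so that $\log\abs{P_j}\meg d_jb$ by the maximum principle on complex lines. Define
\[
v_j\coloneqq\chi*\log\abs{P_j},\qquad u_j\coloneqq v_j+2t_j,\qquad T_{j+1}\coloneqq\{s\in T_j\colon v_j(s)<-t_j\}.
\]

Take $s\in T_{j+1}$ and $x\in B(s,1)$. The function $\omega=d_jb-\log\abs{P_j}$ is non-negative, and $(\chi*\omega)(s)\Meg t_j$. By~\eqref{eq:chi}, $(\chi*\omega)(x)\Meg t_j/\ee$. Since $\chi$ is radial, the sub-mean inequality gives
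\[
\log\abs{P_j(x)}\meg v_j(x)=d_j(\chi*b)(x)-(\chi*\omega)(x)\meg2d_j-t_j/\ee .
\]
If $T_{j+1}\neq\emptyset$, apply~\eqref{eq:remez} to $A=V\cap\bigcup_{s\in T_{j+1}}B(s,1)$. Its measure is at least a constant times $\#T_{j+1}$, because $T$ is separated. We get
\[
\#T_{j+1}\meg CR^{\kappa N}\exp\Big(-\frac{1}{\ee N\delta_j^{1/2}}\Big),
\]
where $C$ depends only on $N$ and on the separation of $T$. If $\delta$ is small enough, the right-hand side is at most $(\delta_{j+1}R^\kappa)^N$ for every $j$. The construction can therefore be iterated, and it stops since $\delta_jR^\kappa\to0$.

\textsc{Step II.} We have $u_j\meg2t_j+d_j(b+1)$, whence (1) for small $\delta$. If $s\in T_i\setminus T_{i+1}$, then $u_i(s)\Meg t_i$. On the other hand, for $j>i$ and small $\delta$,
\[
\max_{B(s,1)}u_j\meg2t_j+2d_j\meg\tfrac12t_i+d_i\meg\tfrac34t_i .
\]
Since $T_i\neq\emptyset$, we have $\delta_iR^\kappa\Meg1$, so that $t_i\Meg\delta^{-1/2}\Meg4$ for small $\delta$. This proves (2).

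Finally, take $s\in T_j$. Since $P_j(s)=0$, Lelong's inequality shows that the positive measure $\Delta\log\abs{P_j}$ gives $B(s,1)$ a mass bounded from below in terms of $N$. Hence, so is the trace of the positive form $\Lc u_j(s;\,\cdot\,)$. Its largest eigenvalue yields $\ell$ such that $\Lc u_j(s;v)\Meg c_1\abs{\ell(v)}^2$. For every $v$, the function $\Lc u_j(\,\cdot\,;v)$ is the convolution of $\chi$ with a positive measure, so that (3) follows from~\eqref{eq:chi}.
\end{proof}

\section{Weighted Bergman Kernels}\label{sec:4}

Fix $\eps>0$, and define on $\C^N$
\[
\phi(z)\coloneqq\eps\big(2[\Im z]-[\Im z]^{1/2}\big)\quad\text{in (R)},\qquad\phi(z)\coloneqq2\eps\abs z^2\quad\text{in (C)}.
\]
Then, $\phi\meg2\eps(1+w_0)$, and there is $c_0>0$ such that
\begin{equation}\label{eq:levi}
\Lc\phi(z;v)\Meg c_0[z-x]^{-3/2}\abs v^2\qquad\text{for every $x\in V$.}
\end{equation}
This is clear in (C). In (R), set $r=[y]$ and $\Pi=\nabla r\otimes\nabla r$. Then, $0\meg\Pi\meg I$, and the Hessian of $2r-r^{1/2}$ is
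\[
\big(2-\tfrac12r^{-1/2}\big)r^{-1}(I-\Pi)+\tfrac14r^{-3/2}\Pi\Meg\tfrac14r^{-3/2}I .
\]

Given a smooth plurisubharmonic $\psi$, let $\Hc_\psi$ be the space of entire functions with $\norm g^2=\int_{\C^N}\abs g^2\ee^{-\phi-\psi}<\infty$, and let $\Kc_\psi$ be its reproducing kernel. It is essential that the constants below do not depend on $\psi$.

\begin{lem}\label{lem:kernel}
The following hold:
\begin{enumerate}
\item there is $C_0>0$ such that, for every $\psi$, every $z\in\C^N$, and every $x\in V$,
\[
\Kc_\psi(z,z)\ee^{-\phi(z)}\meg C_0\max_{B(z,1)}\ee^\psi\qquad\text{and}\qquad\Kc_\psi(x,x)\ee^{-\phi(x)}\Meg C_0^{-1}\ee^{\psi(x)};
\]
\item for every $\eta\in(0,1)$ there is $M_\eta>0$ with the following property. Let $x\in V$, let $\ell$ be a complex linear form of norm $1$, and assume that $\Lc\psi(z;v)\Meg M_\eta\ee^{-\abs{z-x}}\abs{\ell(v)}^2$ for all $z,v$. Then,
\[
\abs{\Kc_\psi(x',x)}^2\meg2\eta\,\Kc_\psi(x,x)\Kc_\psi(x',x')
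\]
for every $x'\in V$ such that $\abs{\ell(x'-x)}\Meg\eta$.
\end{enumerate}
\end{lem}

\begin{proof}
The first inequality in (1) follows from the sub-mean inequality, since on each unit ball $\phi$ differs from a pluriharmonic function by a bounded amount. Translations by elements of $V$ change $\phi$ by a pluriharmonic function, so that we may assume $x=0$ in the remaining assertions.

\textsc{Step I.} Let $Z\subseteq V$ have at most two elements, and set
\[
\sigma(z)\coloneqq N\sum_{a\in Z}\log\frac{\abs{z-a}^2}{L_0^2+\abs{z-a}^2}\meg0,
\]
where $L_0$ is so large that $N/(L_0^2+\abs z^2)\meg\frac14c_0[z]^{-3/2}$ for every $z$. By~\eqref{eq:levi}, the Levi form of $\phi+\psi+\sigma$ is bounded from below by the continuous positive definite form
\[
\Theta(z;v)\coloneqq\tfrac12c_0[z]^{-3/2}\abs v^2+\Lc\psi(z;v).
\]
Let $g$ be smooth, compactly supported, and holomorphic near $Z$. By H\"ormander's estimate (cf.~\cite{Demailly}), there is $u$ such that $\dbar u=\dbar g$ and
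\[
\int\abs u^2\ee^{-\phi-\psi-\sigma}\meg\int\abs{\dbar g}_\Theta^2\,\ee^{-\phi-\psi-\sigma},
\]
where $\abs{\,\cdot\,}_\Theta$ is the norm dual to $\Theta$. The function $u$ is holomorphic near $Z$, and vanishes on $Z$ because $\ee^{-\sigma}$ is not integrable at these points. Thus, $\widetilde g=g-u$ is entire, agrees with $g$ on $Z$, and satisfies
\begin{equation}\label{eq:hormander}
\norm{\widetilde g-g}^2\meg\int\abs{\dbar g}_\Theta^2\,\ee^{-\phi-\psi-\sigma}.
\end{equation}

Fix a smooth $\vartheta\colon[0,\infty)\to[0,1]$ which equals $1$ on $[0,\frac14]$ and $0$ on $[\frac12,\infty)$. By the Ohsawa--Takegoshi theorem~\cite{OhsawaTakegoshi}, there is a holomorphic $f$ on the open unit ball with $f(0)=1$ and $\int\abs f^2\ee^{-\psi}\meg C_N\ee^{-\psi(0)}$. Applying~\eqref{eq:hormander} to $g=\vartheta(\abs z)f$ and $Z=\{0\}$, we get $\widetilde g(0)=1$ and $\norm{\widetilde g}^2\meg C\ee^{-\psi(0)}$. This completes the proof of (1).

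\textsc{Step II.} To prove (2), take $Z=\{0,x'\}$ and, for $L\Meg1$,
\[
\theta(z)\coloneqq\vartheta(\abs{\ell(z)}/\eta)\,\vartheta(\abs z/L).
\]
Then, $\theta=1$ on $B(0,\eta/4)$ and $\theta=0$ on $B(x',\eta/2)$. Hence, $\ee^{-\sigma}\meg C_\eta$ on the support of $\dbar\theta$. The $\dbar$ of the first factor of $\theta$ is a multiple of $\dd\overline\ell$, so that
\[
\abs{\dbar\theta}_\Theta^2\meg C\Big(\frac{\ee^L}{\eta^2M_\eta}+\frac{L^{3/2}}{L^2}\Big).
\]
Choose first $L$, and then $M_\eta$, so large that $\abs{\dbar\theta}_\Theta^2\ee^{-\sigma}\meg\eta^2$ everywhere.

Let $k_0$ and $k_{x'}$ be the normalized reproducing kernels at $0$ and $x'$, and apply~\eqref{eq:hormander} to $g=\theta k_0$. We obtain $\widetilde g\in\Hc_\psi$ such that
\[
\norm{\widetilde g}\meg1+\eta,\qquad\la\widetilde g\,\vert\,k_0\ra=1,\qquad\la\widetilde g\,\vert\,k_{x'}\ra=0 .
\]
Thus, the distance of $k_0$ from $\C k_{x'}$ is at least $(1+\eta)^{-1}$. In other words, $\abs{\la k_0\,\vert\,k_{x'}\ra}^2\meg1-(1+\eta)^{-2}\meg2\eta$.
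\end{proof}

\section{The Reduction Theorem and its consequences}\label{sec:5}

\begin{prop}\label{prop:drop}
Let $c$ be a relation for $w$ whose support $T$ lies in a subspace $V$ of dimension $N\Meg1$, and assume that
\[
\liminf_{R\to\infty}R^{-\kappa N}\#(T\cap B(0,R))=0 .
\]
Then, for every $w'\prec w$, there is a relation for $w'$ on a weak limit of $T$ which is supported in a proper subspace of $V$.
\end{prop}

\begin{proof}
After a translation by an element of $T$, we may assume that $0\in T$. Take $\eps>0$ so that $w-w'\Meg2\eps w_0$, and define $\phi$ as in Section~\ref{sec:4}. Functions on $\C^N$ are extended to $Y$ by means of the orthogonal projection.

\textsc{Step I.} For large $R$ we define a localizing factor $h$. In (C), set $h=1$. In (R), set
\[
h(z)\coloneqq\prod_{i=1}^N\bigg(\frac{\sin(\ee\sqrt Nz_i/R)}{\ee\sqrt Nz_i/R}\bigg)^k,\qquad k=\Big\lfloor\frac{\eps R}{\ee N}\Big\rfloor,
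\]
so that $\abs{h(x)}\meg(R/(\ee\abs x))^k$ for real $x\neq0$. In both cases, $h(0)=1$ and $\abs h\meg\ee^{\eps w_0}$. Set
\[
a_s\coloneqq\abs{c_sh(s)}\ee^{w'(s)+\phi(s)/2}.
\]
Then, $a_0>0$ does not depend on $R$. In addition, there are $C,\eps'>0$, independent of the large number $R$, such that
\begin{equation}\label{eq:decay}
a_s\meg C\exp\big(-\eps'R^\kappa(1+\log(\abs s/R))\big)\qquad\text{for $s\in T$, $\abs s\Meg R$.}
\end{equation}
This follows from the decay of $h$ in (R), and from $a_s\meg\norm c_w\ee^{-\eps\abs s^2}$ in (C).

\textsc{Step II.} Fix $M>0$ with $\ee^M>C_0^2$. By the assumption on $T$, Lemma~\ref{lem:weights} applies with $\beta=\eps'/(2M)$ for some arbitrarily large $R$. Write $\Kc_j$ for $\Kc_{Mu_j}$, and consider
\[
\Xi(s,j)\coloneqq a_s^2\,\Kc_j(s,s)\ee^{-\phi(s)},\qquad s\in T,\quad0\meg j\meg J .
\]
If $i$ is the index for which $0\in T_i\setminus T_{i+1}$, then $\Xi(0,i)\Meg a_0^2/C_0$, by Lemmas~\ref{lem:weights}(2) and~\ref{lem:kernel}(1). For $\abs s>R$, Lemmas~\ref{lem:weights}(1) and~\ref{lem:kernel}(1), together with~\eqref{eq:decay}, give
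\[
\Xi(s,j)\meg C^2C_0\exp\big((2M\beta-2\eps')R^\kappa(1+\log(\abs s/R))\big)\meg C^2C_0\ee^{-\eps'R^\kappa}.
\]
Hence, if $R$ is large enough, $\Xi$ attains a positive maximum at some $(s_*,j_*)$ with $s_*\in T_0$.

We claim that $s_*\in T_{j_*}$. If not, then $s_*\in T_i\setminus T_{i+1}$ for some $i<j_*$, so that
\[
\Xi(s_*,j_*)\meg C_0a_{s_*}^2\ee^{M(u_i(s_*)-1)}\meg C_0^2\ee^{-M}\Xi(s_*,i)<\Xi(s_*,i),
\]
which is impossible. Let $\ell_M$ be the linear form given by Lemma~\ref{lem:weights}(3) for $s_*$ and $j_*$.

\textsc{Step III.} Set $\Kc=\Kc_{j_*}$ and
\[
g\coloneqq\frac{h\,\Kc(\,\cdot\,,s_*)}{\Xi(s_*,j_*)^{1/2}\,\Kc(s_*,s_*)^{1/2}},\qquad c^M_s\coloneqq c_sg(s).
\]
By the maximality of $(s_*,j_*)$,
\begin{equation}\label{eq:peak}
\abs{c^M_s}\ee^{w'(s)}=\bigg(\frac{\Xi(s,j_*)}{\Xi(s_*,j_*)}\bigg)^{1/2}\frac{\abs{\Kc(s,s_*)}}{\sqrt{\Kc(s,s)\Kc(s_*,s_*)}}\meg\frac{\abs{\Kc(s,s_*)}}{\sqrt{\Kc(s,s)\Kc(s_*,s_*)}}\meg1
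\end{equation}
for every $s\in T$, with equality throughout for $s=s_*$.

By Lemmas~\ref{lem:weights}(1) and~\ref{lem:kernel}(1), $\abs g\ee^{-2\eps w_0}$ has polynomial growth on $Y$. Therefore, multiplication by $g$ maps test functions for $w'$ to test functions for $w$. Hence, $c^M$ is a relation for $w'$ of norm $1$. In addition, \eqref{eq:peak} and Lemma~\ref{lem:kernel}(2) show that, if $c_1M\Meg M_\eta$,
\begin{equation}\label{eq:flat}
\abs{c^M_s}\ee^{w'(s)}\meg\sqrt{2\eta}\qquad\text{whenever }\abs{\ell_M(s-s_*)}\Meg\eta .
\end{equation}

Now, translate $c^M$ to $T-s_*$, where $s_*$ depends on $M$. Let $M\to\infty$ along a sequence for which $\ell_M\to\ell$ and Remark~\ref{oss:limit} applies. The limit family lives on a weak limit of $T$ contained in $V$, annihilates the test functions for $w'$, and has modulus $1$ at $0$. By~\eqref{eq:flat}, it is supported in $V\cap\ker\ell$. This is a proper subspace of $V$, since $\ell\neq0$ and $V$ spans $\C^N$.
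\end{proof}

\begin{proof}[Proof of Theorem~\ref{teo:4}.]
Convex combinations of $w$ and $w'$ are weights, so that there are chains of any length between $w'$ and $w$ for the order $\prec$. Starting from $V=X$, apply Proposition~\ref{prop:drop} as long as its assumptions hold. At each step the dimension decreases, and the new support lies in a weak limit of $S$. We never reach $V=\{0\}$, because some test function does not vanish at $0$. The process thus ends with a relation as in the statement, for a weight $w''\Meg w'$. This is also a relation for $w'$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{teo:1}.]
Choose $w'\prec w_1\prec w_2\prec w$. Assume that there is a relation for $w_2$ on a weak limit of $S$. By Theorem~\ref{teo:4}, there is a relation for $w_1$ on some $S'\cap V$, with $S'\in W(S)$, $V\neq\{0\}$, and $D^+(S'\cap V)>0$. This set is interpolating for $\Bc^\infty_{w'}$, which contradicts (1) and (2) of Lemma~\ref{lem:duality}. Hence, $S$ is uniformly minimal for $w_2$ by Lemma~\ref{lem:duality}(3), and Lemma~\ref{lem:duality}(2) concludes the proof.
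\end{proof}

\begin{proof}[Proof of Theorem~\ref{teo:2}.]
If (2) holds, then the assumption of Theorem~\ref{teo:1} is void by Lemma~\ref{lem:density}, whence (1).

Conversely, assume (1), and take $S'\in W(S)$, a subspace $V\neq\{0\}$, and $\eps>0$. Then, $S'$ is uniformly minimal for $\eps w_0$. Restricting the functions $g_s$ to the complex span of $V$, and applying Lemma~\ref{lem:duality}(2) there, we see that $S'\cap V$ is interpolating for the space $\Bc^2_{2\eps w_0}$ of $V$. The theorem of Landau~\cite{Landau} in (R), and that of Lindholm~\cite{Lindholm} in (C), then give $D^+(S'\cap V)\meg C\eps^{\dim V}$, with $C$ depending only on $\dim V$. Let $\eps\to0$ and use Lemma~\ref{lem:density}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{teo:3}.]
\textsc{Step I.} Let $S$ be interpolating for $\Bc^\infty_w$, and let $v$ be a unit vector. By Lemma~\ref{lem:density}, there is $S'\in W(S)$ with $D^+(S'\cap\la v\ra)=D_{\la v\ra}(S)$. Since $S'$ is interpolating, $S'\cap\la v\ra$ is interpolating for the restriction of $w$ to $\C v$. The one-variable theorems of Beurling~\cite{Beurling} and of Seip and Wallst\'en~\cite{Seip,SeipWallsten}, stated in the Introduction, give~\eqref{eq:lines}.

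If $S$ is interpolating for $\Bc^p_w$, then it is interpolating for $\Bc^\infty_{w+\eps w_0}$ for every $\eps>0$, by Lemma~\ref{lem:duality}. The weak inequality follows.

\textsc{Step II.} Assume~\eqref{eq:lines}. By upper semicontinuity, it still holds for some $w'\prec w$. Let $S'\in W(S)$ and $V\neq\{0\}$ satisfy $D^+(S'\cap V)>0$. Then, $V=\la v\ra$ for some unit vector $v$, and $D^+(S'\cap V)<\gamma_{w'}(v)$. By the one-variable theorems, all bounded data on $S'\cap V$ are interpolated by an entire $g$ on $\C v$ with $\abs g\meg C\ee^{w'}$.

Such a $g$ extends to $Y$ with the same bound. In (C), compose it with the $w'$-orthogonal projection onto $\C v$. In (R), let $\lambda_+$ and $\lambda_-$ be points of $K'$ at which $\la\,\cdot\,,v\ra$ is largest and smallest, and take
\[
z\mapsto\ee^{i\la\lambda_-,z-t(z)v\ra}g(t(z)v),\qquad t(z)=\frac{\la\lambda_+-\lambda_-,z\ra}{\la\lambda_+-\lambda_-,v\ra}.
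\]
The modulus of this function is at most $C\max_\pm\ee^{-\la\lambda_\pm,\Im z\ra}\meg C\ee^{w'(z)}$. Thus, Theorem~\ref{teo:1} applies.
\end{proof}

\begin{proof}[Proof of Corollaries~\ref{cor:1} and~\ref{cor:2}.]
Recall that $S$ is interpolating for $\Bc^2_K$ if and only if its exponentials form a Riesz sequence in $L^2(K)$. By Theorem~\ref{teo:2}, condition (1) therefore means, in both corollaries, that $D_V(S)=0$ for every $V\neq\{0\}$. In Corollary~\ref{cor:2}, we take $S=\{(k,P(k))\colon k\in\Z^d\}$.

Let $S\subseteq\Z^m$, and assume that $D^+(S'\cap V)>0$ for some $S'\in W(S)$. We may assume that $0\in S'$. Then, $S'\subseteq\Z^m$, and every finite subset of $S'$ has a translate in $S$. The group $\Z^m\cap V$ must be a lattice in $V$. Splitting it into the cosets of $\Z v$, for a non-zero $v\in\Z^m\cap V$, we see that (2) of Corollary~\ref{cor:1} fails for $v$. Conversely, if it fails for $v$, then $D_{\R v}(S)>0$.

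Next, let $S$ be the graph of $P$, and assume again that $0\in S'$ and $D^+(S'\cap V)>0$. Then, $S'$ is a graph over a subset of $\Z^d$. Counting points, we see that the projection onto $\R^d$ is injective on $V$, and that $V\cap(\Z^d\times\R)$ is a lattice in $V$. As before, there is $(v,\tau)$, with $v\in\Z^d\setminus\{0\}$, such that a coset of $\Z(v,\tau)$ contains more than $\deg P+1$ points of $S'$. Approximating one of them by translated points $(k_j,P(k_j))$ of $S$, we get $P(k_j+rv)-P(k_j)\to r\tau$ for more than $\deg P+1$ integers $r$. By Lagrange interpolation, (2) of Corollary~\ref{cor:2} fails. Conversely, if it fails, then a weak limit of $S$ contains some $\Z(v,\tau)$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:3}.]
Take $f\in\Bc^\infty_{w'}$ with $\abs f\meg\ee^{w'}$ on $S_0\setminus S$, and take $s\in S$. Translating everything, assume that $s=0$. By Theorem~\ref{teo:2} and the proof of Lemma~\ref{lem:duality}, there is an entire $g$ such that $g(0)=1$, $g=0$ on $S\setminus\{0\}$, and $(1+\abs z)\abs{g(z)}\meg C\ee^{w(z)-w'(z)}$, with $C$ independent of $s$.

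The function $z_1gf$ belongs to $\Bc^\infty_w$ and vanishes on $S$. Its norm is therefore bounded by a constant, because $S_0$ is sampling. By Cauchy's estimate, so is its first partial derivative at $0$, which is $f(0)$. Hence, $\abs f\meg C\ee^{w'}$ on $S_0$. Finally, translate an arbitrary point of $X$ to $0$, and apply the sampling inequality for $w\Meg w'$ to the translate of $f$. This bounds $\abs f\ee^{-w'}$ on $X$.
\end{proof}

\section{Traces on Siegel CR Manifolds}\label{sec:6}

\begin{proof}[Proof of Theorem~\ref{teo:5}.]
For $\lambda\in\Lambda_+$, the form $w_\lambda=\la\lambda,\Phi\ra$ is a weight on $E$ in the setting (C).

\textsc{Step I.} Assume the extension property, and take $\lambda\in K$ and $b\in\ell^\infty(S)$. Choose $f\in\Bc^\infty_K(\Nc)$ such that $f_0(s,x)=b_s\ee^{i\la\lambda,x\ra}$ for every $s\in S$. The averages of $f(\zeta,z+x)\ee^{-i\la\lambda,x\ra}$ over $x\in B_F(0,R)$ are bounded in $\Bc^\infty_K(\Nc)$ and have the same traces as $f$.

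A locally uniform cluster point of these averages, for $R\to\infty$, is multiplied by $\ee^{i\la\lambda,x\ra}$ under the translation by $x\in F$. Hence, it has the form $g(\zeta)\ee^{i\la\lambda,z\ra}$, with $g\in\Bc^\infty_{w_\lambda}$ and $g(s)\ee^{-w_\lambda(s)}=b_s$. Thus, $S$ is interpolating for $\Bc^\infty_{w_\lambda}$, and Theorem~\ref{teo:3} gives the density condition.

\textsc{Step II.} Assume the density condition, and take $p\in[1,\infty]$ and $\lambda_0\in K$. By Lemma~\ref{lem:density} and Theorem~\ref{teo:3}, $S$ is uniformly minimal for $(1-2\eps)w_{\lambda_0}$ for some $\eps\in(0,\frac12)$. Let $g_s$ be the corresponding functions, and let $L$ be a closed ball centred at $\lambda_0$ such that $w_\lambda\Meg(1-\eps)w_{\lambda_0}$ for every $\lambda\in L$.

By means of a finite smooth partition of unity near $K$, it suffices to extend data $(a_s)\in\ell^p(S;\Bc^p_{K\cap L}(F))$. Define
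\[
f(\zeta,z)\coloneqq\sum_{s\in S}g_s(\zeta-s)\,a_s\big(z+i\Phi(s)-2i\Phi(\zeta,s)\big).
\]
If $z=x+i\Phi(\zeta)+ih$, then the argument of $a_s$ has imaginary part $h+\Phi(\zeta-s)$, and
\[
H_{K\cap L}(h+\Phi(\zeta-s))\meg H_K(h)-(1-\eps)w_{\lambda_0}(\zeta-s).
\]
The Plancherel--P\'olya inequality $\norm{a(\,\cdot\,+iy)}_{L^q(F)}\meg\ee^{H_{K\cap L}(y)}\norm a_{L^q(F)}$ (cf.~\cite{CalziPeloso}) then gives, for $q=p$ and for $q=\infty$,
\[
\norm{f_h(\zeta,\,\cdot\,)}_{L^q(F)}\meg C\ee^{H_K(h)}\sum_{s\in S}\ee^{-\eps w_{\lambda_0}(\zeta-s)}\norm{a_s}_{L^q(F)} .
\]
Since $\norm{a_s}_{L^\infty(F)}\meg C\norm{a_s}_{L^p(F)}$, the series converges locally uniformly and $f$ has the required growth. Since $S$ is separated, the case $q=p$ shows that $f_0\in L^p(\Nc)$. Hence, $f\in\Bc^p_K(\Nc)$, and $f_0(s,\,\cdot\,)=a_s$ for every $s\in S$ by the choice of the $g_s$.
\end{proof}

\end{document}
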